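\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\renewcommand{\Re}{\operatorname{Re}}
\title[Real trees at infinity and the signature of a path]
{Real trees at infinity of hyperbolic spaces and two conjectures on the signature of a path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the length of a reduced rectifiable path in a Banach space equals
$\lim (n!\,\|S_n\|)^{1/n}$, where $S_n$ is its $n$-th iterated integral and
$\|\cdot\|$ is any reasonable tensor norm. This is the length conjecture of
Hambly--Lyons and Chang--Lyons--Ni. We also prove the conjecture of Lyons and
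Sidorova in its amended form: the logarithm of the signature of a reduced path is
entire exactly when the path is conjugate to a straight segment. Both results
follow from the fact that magnified reduced paths, rolled onto a hyperbolic
space, converge to a real tree.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{The length conjecture}
The signature of a path is the sequence of its iterated integrals. It goes back
to Chen [Ch] and is the basic object of rough path theory (see [LCL]). Hambly and
Lyons [HL] proved that it determines a rectifiable path up to backtracking; see
[BGLY] for rough paths and Banach spaces. In this paper we use the asymptotic
geometry of hyperbolic spaces to read the length of a path from its signature.

Let $V$ be a real Banach space. By a {\it path} we always mean a continuous map
$\gamma:[a,b]\to V$ of finite length $L(\gamma)$. Paths are considered up to
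translation and monotone reparametrization. We write $\alpha*\beta$ for a
concatenation and $\alpha^{-1}$ for the reversed path. The {\it signature} of
$\gamma$ is the formal series $S(\gamma)=1+\sum_{n\ge1}S_n(\gamma)$, where
$$
S_n(\gamma)=\int_{a<t_1<\dots<t_n<b}d\gamma(t_1)\otimes\dots\otimes d\gamma(t_n)
$$
lies in the completed projective tensor power of $V$. Denote the projective norm
by $\|\cdot\|_\wedge$ and the injective one by
$$
\|x\|_\vee=\sup\{|\langle x,f_1\otimes\dots\otimes f_n\rangle| :
f_i\in V^*,\ \|f_i\|\le1\}.
$$
Tensor norms $\|\cdot\|$ are called {\it reasonable} if
$\|\cdot\|_\vee\le\|\cdot\|\le\|\cdot\|_\wedge$ for every $n$. The
Hilbert--Schmidt norms over a Hilbert space are an example.

\begin{definition}
(See [HL].) A path $\gamma:[a,b]\to V$ is {\it tree-like} if there is a
continuous function $h\ge0$ with $h(a)=h(b)=0$ such that
$$
\|\gamma(t)-\gamma(s)\|\le h(s)+h(t)-2\min_{[s,t]}h\qquad\text{for all } s\le t .
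$$
A path is {\it reduced} if every tree-like restriction of it to a subinterval is
constant.
\end{definition}

Tree-like pieces do not affect the signature, so only the length of a reduced
path can be recovered from it.

\begin{theorem}\label{main}
For every reduced path $\gamma$ in a real Banach space and all reasonable tensor
norms,
$$
\lim_{n\to\infty}\bigl(n!\,\|S_n(\gamma)\|\bigr)^{1/n}=L(\gamma).
$$
\end{theorem}

The proof is given in section 3. The problem originates in [HL], and the formula
was stated as a conjecture by Chang, Lyons and Ni [CLN]. For the projective norm
over a Euclidean space it was known when the unit tangent is continuous and when
the path is piecewise linear (see [HL], [LX]). Boedihardjo and Geng [BG2] proved
it for planar paths whose directions are locally confined to an angle less than
$\pi$. It was also known that the limit exists and is positive for every
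non-constant reduced path ([CLN], [BG1]). To our knowledge, its value for a
general reduced path had not been determined even in the Euclidean plane.

\subsection{Rolling a real tree onto a hyperbolic space}
Let $\dim V<\infty$ and let $\Phi$ be a real-linear map from $V$ to the complex
$N\times N$ matrices. Put
$\Phi^{(n)}(v_1\otimes\dots\otimes v_n)=\Phi(v_1)\cdots\Phi(v_n)$. The
{\it development} of a path $\gamma$ is the matrix
\begin{equation}\label{dev}
\Gamma^\Phi(\gamma)=I+\sum_{n\ge1}\Phi^{(n)}(S_n(\gamma)).
\end{equation}
If $\gamma$ has unit speed, this is the final value of the solution of
$Y'=Y\Phi(\gamma')$ starting at $I$. For the Euclidean space $\R^d$, with norm
$|\cdot|$, take
$$
H(v)=\begin{pmatrix}0&v^T\\ v&0\end{pmatrix}.
$$
For $\lambda>0$ the matrix $\Gamma^{\lambda H}(\gamma)$ lies in $SO_0(d,1)$ and
acts on the hyperboloid model of $\HH^d$. Let $O=(1,0,\dots,0)$. Then
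$x_\lambda(\gamma)=\Gamma^{\lambda H}(\gamma)O$ is the endpoint of the curve
obtained by rolling the magnified path $\lambda\gamma$ onto $\HH^d$.

\begin{definition}
Let $\mathcal T_d$ be the set of reduced unit speed paths
$\alpha:[0,L(\alpha)]\to\R^d$ with $\alpha(0)=0$. The {\it separation moment} $s$
of $\alpha,\beta\in\mathcal T_d$ is the largest number such that $\alpha=\beta$
on $[0,s]$. Set
$$
d_{\mathcal T}(\alpha,\beta)=L(\alpha)+L(\beta)-2s .
$$
\end{definition}

\begin{theorem}\label{roll}
For all $\alpha,\beta\in\mathcal T_d$,
$$
\lim_{R\to\infty}\frac1R\int_R^{2R}
\left|\frac{d_{\HH^d}(x_\lambda(\alpha),x_\lambda(\beta))}{\lambda}
-d_{\mathcal T}(\alpha,\beta)\right|d\lambda=0 .
$$
\end{theorem}

We prove this in section 2.4. Its model is a construction of Dyubina and
Polterovich [DP]. They realize the universal $\R$-tree as a space of piecewise
constant functions, with the distance given by the separation moment. Each
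function then steers a long broken geodesic in a negatively curved manifold, and
the rescaled distances between the endpoints converge to the distances in the
tree. They call this an {\it isometric embedding at infinity}.
Theorem \ref{roll} is such an embedding, with convergence in the mean, in which
the steering function $\alpha'$ is merely measurable. The use of hyperbolic
development in the study of signatures is due to Hambly and Lyons [HL].

The proof in [DP] passes the corners one at a time and controls the angle at each
of them. A measurable direction admits no such control, so we argue in the
opposite order. We first show that the rescaled distances have a limit, which is
necessarily a tree metric. Then we show that the original path factors through
the limit tree, and therefore a reduced path cannot fold in it. Both facts come
from letting $\lambda$ be complex.

\subsection{The logarithm of the signature}
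Write $\log S(\gamma)=\sum_{n\ge1}\ell_n(\gamma)$, where $\ell_n(\gamma)$ has
degree $n$. This series is {\it entire} if $\|\ell_n(\gamma)\|^{1/n}\to0$. Lyons
and Sidorova [LS] conjectured that this happens only for straight segments, and
proved it for two special classes of paths. The statement has to be amended to
allow conjugates of segments (see [BGW]).

\begin{theorem}\label{log}
Let $\gamma$ be a reduced path in a real Banach space with reasonable tensor
norms. The series $\log S(\gamma)$ is entire if and only if
$\gamma=\alpha*\beta*\alpha^{-1}$, where $\alpha$ is a path and $\beta$ is a
straight segment (either may be constant).
\end{theorem}

This theorem is proved in section 4. The closest results known to us are the
following. Friz, Lyons and Seigal [FLS] showed that a reduced path with a
polynomial log-signature is straight. Boedihardjo, Geng and Wang [BGW] showed
that a path lies on a line if its log-signature is entire on every subinterval.
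Developments depending on a complex parameter were applied to this problem in
[LS] and [BGW].

\section{Real trees and hyperbolic development}

\subsection{Properties of the signature}
We use the following standard facts (see [LCL]).

\smallskip
\noindent (S1) $S(\alpha*\beta)=S(\alpha)\otimes S(\beta)$ and
$S(\alpha^{-1})=S(\alpha)^{-1}$. The developments (\ref{dev}) obey the same
rules.

\noindent (S2) $\|S_n(\gamma)\|_\wedge\le L(\gamma)^n/n!$. For a bounded linear
map $P$ we have $S_n(P\gamma)=P^{\otimes n}S_n(\gamma)$ and
$\|P^{\otimes n}x\|_\vee\le\|P\|^n\|x\|_\vee$.

\noindent (S3) (Shuffle identity.) The product of
$\langle S_n,f_1\otimes\dots\otimes f_n\rangle$ and
$\langle S_k,f_{n+1}\otimes\dots\otimes f_{n+k}\rangle$ is a sum of
$\binom{n+k}{n}$ terms
$\langle S_{n+k},f_{\pi(1)}\otimes\dots\otimes f_{\pi(n+k)}\rangle$, where the
$\pi$ are permutations.

\noindent (S4) A tree-like path in a finite-dimensional space has signature $1$.
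This is the easier half of the uniqueness theorem of [HL].
\smallskip

Put
$$
\sigma(\gamma)=\limsup_{n\to\infty}\bigl(n!\,\|S_n(\gamma)\|_\vee\bigr)^{1/n}.
$$
By (S2), $\sigma(\gamma)\le L(\gamma)$, and $\sigma(P\gamma)\le\sigma(\gamma)$
whenever $\|P\|\le1$.

Matrices always carry the Euclidean operator norm. Suppose that each entry
$\Phi_{kl}$ of $\Phi$ is a complex multiple of a real functional, and let $B$ be
the matrix of the norms $B_{kl}=\|\Phi_{kl}\|$. The $(k_0,k_n)$ entry of
$\Phi^{(n)}(x)$ is the sum over $k_1,\dots,k_{n-1}$ of the numbers
$\langle x,\Phi_{k_0k_1}\otimes\dots\otimes\Phi_{k_{n-1}k_n}\rangle$. Its modulus
is thus at most $\|x\|_\vee(B^n)_{k_0k_n}$, and hence
\begin{equation}\label{entry}
\|\Phi^{(n)}(x)\|\le\|B\|^n\|x\|_\vee .
\end{equation}
Summing the series (\ref{dev}), we obtain
\begin{equation}\label{type}
\limsup_{\lambda\to+\infty}\frac{\log\|\Gamma^{\lambda\Phi}(\gamma)\|}{\lambda}
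\le\|B\|\,\sigma(\gamma).
\end{equation}

\subsection{Paths factoring through a real tree}
\begin{definition}
A pseudometric $\rho$ on $[a,b]$ is {\it admissible} for a path
$\gamma:[a,b]\to V$ if it satisfies the four-point condition
$$
\rho(t_1,t_2)+\rho(t_3,t_4)\le
\max\{\rho(t_1,t_3)+\rho(t_2,t_4),\ \rho(t_1,t_4)+\rho(t_2,t_3)\}
$$
and if $\|\gamma(t)-\gamma(s)\|\le\rho(s,t)\le L(\gamma|_{[s,t]})$ for all
$s\le t$.
\end{definition}

Let $T$ be the metric space obtained from $([a,b],\rho)$ by identifying points at
distance zero. The projection $p:[a,b]\to T$ is continuous and rectifiable. A
connected metric space satisfying the four-point condition is an $\R$-tree (see
[Ev, Ch.~3]), so $T$ is one. Moreover, $\gamma=\psi\circ p$ for a $1$-Lipschitz
map $\psi:T\to V$.

\begin{lemma}\label{tree}
Let $\rho$ be admissible for $\gamma$.

(i) If $\dim V<\infty$, then the restriction of $\psi$ to the segment
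$[p(s),p(t)]$ is a path of length at most $\rho(s,t)$ with the same signature as
$\gamma|_{[s,t]}$.

(ii) If $\gamma|_{[s,t]}$ is reduced, then $\rho(s,t)=L(\gamma|_{[s,t]})$.

(iii) Suppose that $[a,b]=[-L_1,L_2]$ and that $\alpha(t)=\gamma(-t)$,
$0\le t\le L_1$, and $\beta(t)=\gamma(t)$, $0\le t\le L_2$, are reduced unit
speed paths. Then $\alpha=\beta$ on $[0,c]$, where $2c=L_1+L_2-\rho(-L_1,L_2)$.
\end{lemma}

\noindent{\bf Proof.}
We first check that $\psi\circ q$ is tree-like for every rectifiable loop $q$ in
$T$. Let $o$ be the base point of $q$ and put $h(t)=d_T(o,q(t))$. For $t\le t'$
the path $q|_{[t,t']}$ covers the segment $[q(t),q(t')]$. The point of this
segment nearest to $o$ is at distance
$\frac12(h(t)+h(t')-d_T(q(t),q(t')))$ from $o$. Therefore
$$
\|\psi(q(t'))-\psi(q(t))\|\le d_T(q(t),q(t'))\le h(t)+h(t')-2\min_{[t,t']}h .
$$

(i) Apply this to the loop formed by $p|_{[s,t]}$ and the segment $[p(t),p(s)]$,
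and use (S4) and (S1). The length bound holds because $\psi$ is $1$-Lipschitz.

(ii) We may assume that $\gamma$ has unit speed on $[s,t]$. If $p(u)=p(u')$ for
some $s\le u<u'\le t$, then $\gamma|_{[u,u']}$ is tree-like and non-constant,
which is impossible. Hence $p$ is injective on $[s,t]$. An arc in an $\R$-tree is
a geodesic segment, so for every partition $s=t_0<\dots<t_k=t$ we have
$$
\rho(s,t)=\sum_j\rho(t_{j-1},t_j)\ge\sum_j\|\gamma(t_j)-\gamma(t_{j-1})\| .
$$
It remains to take the supremum over all partitions.

(iii) By (ii), the maps $t\mapsto p(-t)$ and $t\mapsto p(t)$ are unit speed
geodesics issuing from $p(0)$. In a tree they coincide up to time $c$. Now apply
$\psi$. \qed

\subsection{Regular growth of subharmonic functions}
The next lemma is a weak form of a theorem of Ahlfors and Heins [AH]. We include
a proof.

\begin{lemma}\label{growth}
Let $u$ be a continuous subharmonic function in the half-plane $\Re z>0$ such
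that $0\le u(z)\le C\Re z$. Put $\tau=\sup u(z)/\Re z$. Then
$$
\lim_{R\to\infty}\frac1R\int_R^{2R}\left|\frac{u(\lambda)}\lambda-\tau\right|
d\lambda=0 .
$$
\end{lemma}

\noindent{\bf Proof.}
The function $v=\tau\Re z-u$ is non-negative and superharmonic. By the Riesz
decomposition theorem (see [Ra]),
$$
v(z)=h(z)+\int G(z,\zeta)\,d\nu(\zeta),\qquad
G(z,\zeta)=\log\left|\frac{z+\bar\zeta}{z-\zeta}\right|,
$$
where $\nu$ is a positive measure on the half-plane and $h$ is harmonic with
$0\le h\le v\le\tau\Re z$. By reflection and Liouville's theorem, $h=c\Re z$ for
some $c\ge0$. Since $\inf v(z)/\Re z=0$, we get $h=0$.

The identity $|\lambda+\bar\zeta|^2-|\lambda-\zeta|^2=4\lambda\Re\zeta$ gives,
for $\lambda>0$,
$$
\frac{2\lambda\Re\zeta}{|\lambda+\zeta|^2}\le G(\lambda,\zeta)\le
\frac{2\lambda\Re\zeta}{|\lambda-\zeta|^2}.
$$
As $v(1)<\infty$, the left inequality shows that $\Re\zeta/|1+\zeta|^2$ is
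$\nu$-integrable. Next, there is an absolute constant $C_0$ such that
$$
\int_1^2G(\lambda,\zeta)\,d\lambda\le C_0\frac{\Re\zeta}{|1+\zeta|^2}.
$$
If $\zeta$ is at distance at least $1/2$ from $[1,2]$, this follows from the
right inequality. The remaining $\zeta$ lie in a compact subset of the
half-plane, where the integral is bounded because the singularity of $G$ is
logarithmic. Since $G(R\lambda,\zeta)=G(\lambda,\zeta/R)$, we conclude that
$$
\frac1R\int_R^{2R}\frac{v(\lambda)}\lambda\,d\lambda\le
\frac1{R^2}\int_R^{2R}v(\lambda)\,d\lambda\le
C_0\int\frac{\Re\zeta}{|R+\zeta|^2}\,d\nu(\zeta).
$$
The last integral tends to zero by dominated convergence. \qed

\subsection{Proof of Theorem \ref{roll}}
For a path $\gamma$ in the Euclidean space $\R^d$ and $z\in\C$ put
$$
u_\gamma(z)=\log\|\Gamma^{zH}(\gamma)\|,\qquad
\tau(\gamma)=\sup_{\Re z>0}\frac{u_\gamma(z)}{\Re z}.
$$
By (\ref{dev}), $\tau(\gamma)$ depends only on the signature of $\gamma$.

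\begin{lemma}\label{hyp}
Let $\gamma:[a,b]\to\R^d$ be an arbitrary path.

(i) For $\lambda>0$ we have
$u_\gamma(\lambda)=d_{\HH^d}(O,x_\lambda(\gamma))$, and
$$
\lim_{R\to\infty}\frac1R\int_R^{2R}
\left|\frac{u_\gamma(\lambda)}\lambda-\tau(\gamma)\right|d\lambda=0 .
$$

(ii) The formula $\rho(s,t)=\rho(t,s)=\tau(\gamma|_{[s,t]})$, $s\le t$, defines
an admissible pseudometric for $\gamma$.

(iii) The number $\tau(\gamma)$ is the minimal length of a path with the same
signature as $\gamma$. Every path attaining this minimum is reduced. If $\gamma$
is reduced, then $\tau(\gamma)=L(\gamma)$.
\end{lemma}

\noindent{\bf Proof.}
(i) The matrix $H(v)$ is real symmetric, with eigenvalues $\pm|v|$ and $0$. Every
$g\in SO_0(d,1)$ can be written as $k_1\exp(rH(e_1))k_2$, where $k_1,k_2$ are
rotations about $O$ and $r=d_{\HH^d}(O,gO)$. Thus $\|g\|=e^r$, which is the first
claim.

The matrix $\Gamma^{zH}(\gamma)$ is an entire function of $z$ with determinant
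$1$. Hence $u_\gamma$ is continuous, subharmonic and non-negative. Give $\gamma$
unit speed. If a row vector $y$ solves $y'=z\,yH(\gamma')$, then
$(|y|^2)'=2\Re z\cdot yH(\gamma')y^*\le2|\Re z|\,|y|^2$. Therefore
\begin{equation}\label{strip}
0\le u_\gamma(z)\le L(\gamma)\,|\Re z| ,
\end{equation}
and Lemma \ref{growth} applies.

(ii) Put $x_\lambda^t=x_\lambda(\gamma|_{[a,t]})$. By (S1), for $s\le t$,
$$
d_{\HH^d}(x_\lambda^s,x_\lambda^t)=u_{\gamma|_{[s,t]}}(\lambda).
$$
Fix four times $t_1,\dots,t_4$ and add the six integrals given by (i). We find a
single sequence $\lambda_i\to\infty$ along which
$\lambda_i^{-1}d_{\HH^d}(x_{\lambda_i}^{t_j},x_{\lambda_i}^{t_k})\to\rho(t_j,t_k)$
for all $j,k$. Distances in $\HH^d$ satisfy the triangle inequality, and they
satisfy the four-point condition up to a universal additive constant (see [GhH]).
So $\rho$ is a pseudometric satisfying the four-point condition.

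The bound $\rho(s,t)\le L(\gamma|_{[s,t]})$ follows from (\ref{strip}). For the
lower bound put $\Delta=\gamma(t)-\gamma(s)$ and let $\lambda$ tend to $+0$. Then
$\Gamma^{\lambda H}(\gamma|_{[s,t]})=I+\lambda H(\Delta)+O(\lambda^2)$, so
$u_{\gamma|_{[s,t]}}(\lambda)/\lambda\to|\Delta|$. Since $\rho(s,t)$ is the
supremum over the whole half-plane, $\rho(s,t)\ge|\Delta|$.

(iii) By (\ref{strip}), any path with the same signature as $\gamma$ has length
at least $\tau(\gamma)$. By Lemma \ref{tree}(i), one of them has length at most
$\tau(\gamma)$. A shortest one is reduced, because a non-constant tree-like piece
could be deleted without changing the signature, by (S4) and (S1). The last claim
is Lemma \ref{tree}(ii). \qed

\smallskip
Now let $\alpha,\beta\in\mathcal T_d$ have separation moment $s$, and put
$\gamma=\alpha^{-1}*\beta$. Then
$d_{\HH^d}(x_\lambda(\alpha),x_\lambda(\beta))=u_\gamma(\lambda)$, so by
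Lemma \ref{hyp}(i) it suffices to show that
$\tau(\gamma)=d_{\mathcal T}(\alpha,\beta)$. Cancelling the common initial part
of $\alpha$ and $\beta$ does not change $S(\gamma)$. Hence
$\tau(\gamma)\le d_{\mathcal T}(\alpha,\beta)$. On the other hand,
Lemma \ref{tree}(iii) gives $2s\ge L(\alpha)+L(\beta)-\tau(\gamma)$, which is the
opposite inequality. Theorem \ref{roll} is proved. \qed

\section{Proof of Theorem \ref{main}}

\subsection{Reduced paths in $\ell_\infty^m$}
Hyperbolic development measures only Euclidean length, and the constant $\|B\|$
in (\ref{type}) is too large for it. We therefore deform it into an almost
diagonal development. The maximum principle will show that no cancellation
appears during the deformation.

Denote by $\kappa(A)$ the largest real part of an eigenvalue of a matrix $A$.

\begin{lemma}\label{upper}
Let $A(t)$, $0\le t\le L$, be a bounded measurable matrix function, and let
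$Y_\lambda'=\lambda Y_\lambda A$, $Y_\lambda(0)=I$. Then
$$
\limsup_{\lambda\to+\infty}\frac{\log\|Y_\lambda(L)\|}\lambda\le
\int_0^L\kappa(A(t))\,dt .
$$
\end{lemma}

\noindent{\bf Proof.}
Fix $\delta>0$ and a compact set $K$ containing the values of $A$. For a
Hermitian inner product $q$ on row vectors put
$\kappa_q(X)=\max\{\Re q(yX,y):q(y,y)=1\}$. For each matrix $X$ there is a $q$
with $\kappa_q(X)<\kappa(X)+\delta$: make $X$ triangular and rescale the basis so
that the off-diagonal entries are small. This inequality is an open condition on
$X$, so finitely many products $q_1,\dots,q_k$ suffice for all $X\in K$.

Choose a measurable index $j(t)$ with
$\kappa_{q_{j(t)}}(A(t))<\kappa(A(t))+\delta$. All these functions are bounded on
$K$. Changing $j$ on a set of sufficiently small measure, we get a step function
$\tilde\jmath$ with finitely many steps such that
$$
\int_0^L\kappa_{q_{\tilde\jmath(t)}}(A(t))\,dt\le
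\int_0^L\kappa(A(t))\,dt+\delta L+\delta .
$$
On a step $E$ where $\tilde\jmath=j$, the $q_j$-norm of a row of $Y_\lambda$ is
multiplied by at most $\exp(\lambda\int_E\kappa_{q_j}(A))$. Each change of norm
costs a factor independent of $\lambda$. Let $\lambda\to\infty$ and then
$\delta\to0$. \qed

\begin{lemma}\label{sup}
If $\gamma$ is a reduced path in $\ell_\infty^m$, then
$\sigma(\gamma)=L(\gamma)$.
\end{lemma}

\noindent{\bf Proof.}
Let $L=L(\gamma)>0$ and parametrize $\gamma$ so that $\|\gamma'(t)\|_\infty=1$
almost everywhere on $[0,L]$. We need to show that $\sigma(\gamma)\ge L$.

\smallskip
\noindent{\bf Step 1.}
For $v\in\R^m$ let $\hat v=(v,-v)\in\R^{2m}$. The largest coordinate of $\hat v$
is $\|v\|_\infty$. Fix $\eta>0$ and for $z\in\C$ put
$$
\Phi_z(v)=\begin{pmatrix}0&\eta\hat v^T\\
\eta\hat v&z\operatorname{diag}\hat v\end{pmatrix}.
$$
Suppose that $z\in[0,1]$ and $\|v\|_\infty=1$. Then $\Phi_z(v)$ is real
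symmetric. It has a principal submatrix
$\left(\begin{smallmatrix}0&\eta\\ \eta&z\end{smallmatrix}\right)$, so its largest
eigenvalue is strictly greater than $z$. By Cauchy's interlacing theorem, its
second eigenvalue is at most the largest eigenvalue of
$z\operatorname{diag}\hat v$, which is $z$. Thus the largest eigenvalue is simple.

The matrices having exactly one eigenvalue of maximal real part, counted with
algebraic multiplicity, form an open set. On this set that eigenvalue $\mu$ is a
holomorphic function of the matrix. By compactness, there is a connected open
neighbourhood $U\subset\C$ of $[0,1]$ such that $\Phi_z(v)$ belongs to this set
for all $z\in U$ and $\|v\|_\infty=1$. Hence
$$
M(z)=\int_0^L\mu\bigl(\Phi_z(\gamma'(t))\bigr)\,dt
$$
is holomorphic in $U$, and $M(1)\ge L$.

\smallskip
\noindent{\bf Step 2.}
For $\lambda>0$ consider the function
$$
w_\lambda(z)=\frac{\log\|\Gamma^{\lambda\Phi_z}(\gamma)\|}\lambda-\Re M(z),
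\qquad z\in U .
$$
These functions are subharmonic. They are locally bounded above, uniformly in
$\lambda$, by Gronwall's inequality. By Lemma \ref{upper},
$\limsup_{\lambda\to\infty}w_\lambda(z)\le0$ at every point of $U$.

At $z=0$ we have $\Phi_0(v)=H(\eta\hat v)$. The path $\eta\hat\gamma$ in the
Euclidean space $\R^{2m}$ is the image of $\gamma$ under an injective linear map,
so it is reduced. Its length is $\int\eta|\hat\gamma'|\,dt=M(0)$. By
Lemma \ref{hyp}(i) and (iii), there is a sequence $\lambda_i\to\infty$ with
$w_{\lambda_i}(0)\to0$.

Put $w=\limsup_iw_{\lambda_i}\le0$ and $Z=\{z\in U:w(z)=0\}$. Then $0\in Z$. By
Fatou's lemma, $w(z_0)$ does not exceed the mean of $w$ over any closed disc in
$U$ centred at $z_0$. So if $z_0\in Z$, then almost every point of such a disc is
in $Z$. It follows that the closure of $Z$ in $U$ is open. Since $U$ is
connected, $Z$ is dense in $U$.

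\smallskip
\noindent{\bf Step 3.}
Each entry of $\Phi_z$ is a multiple of a coordinate functional. The matrix of
their norms is
$$
B=\begin{pmatrix}0&\eta\mathbf 1^T\\ \eta\mathbf 1&|z|I\end{pmatrix},
\qquad \|B\|\le|z|+\eta\sqrt{2m},
$$
where $\mathbf 1=(1,\dots,1)\in\R^{2m}$. For $z\in Z$, inequality (\ref{type})
gives
$$
\Re M(z)=\limsup_{i\to\infty}
\frac{\log\|\Gamma^{\lambda_i\Phi_z}(\gamma)\|}{\lambda_i}
\le(|z|+\eta\sqrt{2m})\,\sigma(\gamma).
$$
Letting $z\to1$ within $Z$, we obtain $L\le(1+\eta\sqrt{2m})\sigma(\gamma)$.
Since $\eta>0$ is arbitrary, the lemma follows. \qed

\subsection{Passage to Banach spaces}
A finite-dimensional image of a reduced path need not be reduced, so we need a
statement about all paths.

\begin{lemma}\label{adm}
For every path $\gamma$ in $\ell_\infty^m$, the function
$(s,t)\mapsto\sigma(\gamma|_{[s,t]})$, extended by symmetry, is an admissible
pseudometric.
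\end{lemma}

\noindent{\bf Proof.}
Regard $\gamma$ as a path in the Euclidean space $\R^m$, and let
$\gamma=\psi\circ p$ be its factorization through the tree $T$ given by
Lemma \ref{hyp}(ii). For $x,y\in T$ let $D(x,y)$ be the $\ell_\infty$-length of
$\psi|_{[x,y]}$. This function is additive along segments. On a finite subtree it
is therefore the path distance for some non-negative edge lengths. Hence $D$ is a
pseudometric satisfying the four-point condition.

By Lemma \ref{tree}(i), the path $\psi|_{[p(s),p(t)]}$ has the same signature as
$\gamma|_{[s,t]}$, and its Euclidean length is at most $\tau(\gamma|_{[s,t]})$.
By Lemma \ref{hyp}(iii) it is reduced; this property is the same for equivalent
norms. Now Lemma \ref{sup} gives $\sigma(\gamma|_{[s,t]})=D(p(s),p(t))$. The
right side is at least $\|\gamma(t)-\gamma(s)\|_\infty$, and the left side is at
most the $\ell_\infty$-length of $\gamma|_{[s,t]}$. \qed

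\smallskip
Let $\gamma$ be a reduced path in a Banach space $V$. The closed span $V_0$ of
its increments is separable. Choose $f_1,f_2,\ldots\in V^*$ of norm at most $1$
such that $\|v\|=\sup_j|f_j(v)|$ on $V_0$, and put
$$
P_m=(f_1,\dots,f_m):V\to\ell_\infty^m .
$$
By (S2), the numbers $\sigma(P_m\gamma|_{[s,t]})$ do not decrease with $m$ and
are at most $L(\gamma|_{[s,t]})$. By Lemma \ref{adm}, their limit is a
pseudometric which satisfies the four-point condition and is at least
$\sup_m\|P_m(\gamma(t)-\gamma(s))\|=\|\gamma(t)-\gamma(s)\|$. So the limit is
admissible for $\gamma$, and Lemma \ref{tree}(ii) yields
\begin{equation}\label{proj}
\lim_{m\to\infty}\sigma(P_m\gamma|_{[s,t]})=L(\gamma|_{[s,t]})
\qquad\text{for all } s\le t .
\end{equation}
Since $\sigma(P_m\gamma)\le\sigma(\gamma)\le L(\gamma)$, we have proved that
$\sigma(\gamma)=L(\gamma)$.

\subsection{Existence of the limit}
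It remains to replace the upper limit by a limit. Here we follow [CLN]. The
necessary non-vanishing statement is due to Boedihardjo and Geng [BG1]; we deduce
it from section 2.

\begin{lemma}\label{nonzero}
If $\alpha\in\mathcal T_d$ is non-constant, then $S_n(\alpha)\ne0$ for all large
$n$.
\end{lemma}

\noindent{\bf Proof.}
The set of $n\ge1$ with $S_n(\alpha)\ne0$ is non-empty because
$\tau(\alpha)=L(\alpha)>0$. It is closed under addition by (S3). So it suffices
to show that its greatest common divisor $k$ equals $1$.

If $k\ge3$, then $u_\alpha(\lambda)=u_\alpha(e^{2\pi i/k}\lambda)$ by
(\ref{dev}). Now (\ref{strip}) gives
$u_\alpha(\lambda)\le\lambda L(\alpha)|\cos(2\pi/k)|$ for $\lambda>0$,
contradicting Lemma \ref{hyp}. If $k=2$, then $\alpha$ and $-\alpha$ have the
same signature, so $x_\lambda(\alpha)=x_\lambda(-\alpha)$ for all $\lambda$.
Theorem \ref{roll} gives $\alpha=-\alpha$, which is absurd. \qed

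\smallskip
Let $\gamma$ be a non-constant reduced path in $V$, and put
$a_n=n!\,\|S_n(\gamma)\|_\vee$. By (\ref{proj}), some $P_m\gamma$ has a
non-trivial signature. By Lemma \ref{hyp}(iii), this is the signature of a
non-constant reduced path. Lemma \ref{nonzero} then gives an $n_0$ such that
$a_n>0$ for $n\ge n_0$.

By (S3), $a_{n+k}\ge a_na_k$. Fix $k\ge1$ and write a large $n$ as $jk+r$ with
$n_0\le r<n_0+k$. Then $a_n\ge a_k^ja_r$, so $\liminf a_n^{1/n}\ge a_k^{1/k}$. As
$k$ is arbitrary, $a_n^{1/n}$ converges to $\sigma(\gamma)=L(\gamma)$. Finally,
for any reasonable norms we have $a_n\le n!\,\|S_n(\gamma)\|\le L(\gamma)^n$.
Theorem \ref{main} is proved. \qed

\section{Proof of Theorem \ref{log}}

\subsection{Entire logarithms in Euclidean spaces}
We start with a matrix version of the Borel--Carath\'eodory argument.

\begin{lemma}\label{spec}
Let $A(z)$ be an entire $N\times N$ matrix function with $A(0)=0$, and suppose
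that $\kappa(A(z))\le C|z|$ for some $C>0$ and all $z$. Then $A(z)$ and $zA'(0)$
have the same characteristic polynomial.
\end{lemma}

\noindent{\bf Proof.}
Fix $R>0$. For $|z|<R$ the eigenvalues $\mu$ of $A(z)$ satisfy $\Re\mu<CR$. Hence
$W(z)=A(z)(2CR\cdot I-A(z))^{-1}$ is holomorphic in this disc, and its
eigenvalues $w=\mu/(2CR-\mu)$ satisfy $|w|<1$. The non-leading coefficients of
the characteristic polynomial of $W(z)$ are bounded by $2^N$ and vanish at $z=0$.
By the Schwarz lemma they are bounded by $2^N|z|/R$.

Thus there is $c=c(N)\in(0,1)$ such that for $|z|\le cR$ all $w$ satisfy
$|w|\le1/2$. In that case $|\mu|=2CR|w|/|1+w|\le2CR$. Taking $R=|z|/c$, we see
that the spectral radius of $A(z)$ is at most $2C|z|/c$ for every $z$. The $k$-th
elementary symmetric function of the eigenvalues is therefore an entire function
bounded by a multiple of $|z|^k$. So it is a constant times $z^k$, and the
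constant is found by letting $z\to0$. \qed

\begin{lemma}\label{square}
Let $\gamma:[a,b]\to\R^d$ be a path, not necessarily reduced, such that
$\|\ell_n(\gamma)\|_\vee^{1/n}\to0$. Put $\Delta=\gamma(b)-\gamma(a)$. Then
$$
\tau(\gamma*\gamma)\le\tau(\gamma)+|\Delta| .
$$
\end{lemma}

\noindent{\bf Proof.}
By (\ref{entry}), the function $A(z)=\sum_{n\ge1}z^nH^{(n)}(\ell_n(\gamma))$ is
entire. The identity $\exp A(z)=\Gamma^{zH}(\gamma)$ holds for formal power
series, and hence for all $z$. So
$\kappa(A(z))\le u_\gamma(z)\le L(\gamma)|z|$. Since $A'(0)=H(\Delta)$,
Lemma \ref{spec} shows that for $\lambda>0$ the matrix
$g=\Gamma^{\lambda H}(\gamma)$ has spectral radius $e^{\lambda|\Delta|}$.

In a suitable orthonormal basis of $\C^{d+1}$ we have $g=g_1+g_2$, where $g_1$ is
diagonal and $g_2$ is strictly upper triangular. Here
$\|g_1\|=e^{\lambda|\Delta|}\ge1$ and $\|g_2\|\le2\|g\|$. In the expansion of
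$(g_1+g_2)^k$, the terms with more than $d$ factors $g_2$ vanish. Therefore
$$
\|g^k\|\le2^ke^{k\lambda|\Delta|}(2\|g\|)^d .
$$
Let $\tau_k$ be the value of $\tau$ on the concatenation of $k$ copies of
$\gamma$, with $\tau_0=0$. By Lemma \ref{hyp}(i) and (\ref{strip}),
\begin{equation}\label{power}
\tau_k\le k|\Delta|+d\cdot L(\gamma).
\end{equation}

Consider the concatenation of $k+1$ copies, with junction times
$t_0,\dots,t_{k+1}$. The pseudometric of Lemma \ref{hyp}(ii) satisfies
$\rho(t_i,t_j)=\tau_{|i-j|}$. The four-point condition for the pairs $(t_0,t_k)$
and $(t_{k-1},t_{k+1})$ reads
$$
\tau_k+\tau_2\le\max\{\tau_{k-1},\tau_{k+1}\}+\tau_1 .
$$
We may assume that $\tau_2>\tau_1$. Then $\tau_k\ge\tau_{k-1}$ implies
$\tau_{k+1}\ge\tau_k+\tau_2-\tau_1$. Since $\tau_1\ge\tau_0$, induction gives
$\tau_k\ge(k-1)(\tau_2-\tau_1)$. Comparing with (\ref{power}) as $k\to\infty$, we
obtain $\tau_2-\tau_1\le|\Delta|$. \qed

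\subsection{The general case}
If $\gamma=\alpha*\beta*\alpha^{-1}$ and $\beta$ is a straight segment with
increment $v$, then $\log S(\gamma)=S(\alpha)\otimes v\otimes S(\alpha^{-1})$. By
(S2), $\|\ell_n(\gamma)\|_\wedge\le\|v\|(2L(\alpha))^{n-1}/(n-1)!$, so the series
is entire.

Conversely, let $\gamma$ be reduced and suppose that
$\|\ell_n(\gamma)\|_\vee^{1/n}\to0$. By (S2), the last condition is inherited by
the images of $\gamma$ under bounded linear maps.

\smallskip
\noindent{\bf Step 1.}
We reduce to the case $V=\ell_2$. With the functionals of section 3.2, put
$Jv=(2^{-j}f_j(v))_{j\ge1}\in\ell_2$. If $J\gamma|_{[s,t]}$ is tree-like, then so
is its linear image $P_m\gamma|_{[s,t]}$ for every $m$. By (S4) and (\ref{proj}),
$\gamma|_{[s,t]}$ is then constant. Hence $J\gamma$ is reduced. The map $J$ is
linear and injective on $V_0$, so a decomposition of $J\gamma$ of the required
form gives one of $\gamma$.

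\smallskip
\noindent{\bf Step 2.}
Let $\gamma:[0,L]\to\ell_2$ have unit speed, and put
$\Delta=\gamma(L)-\gamma(0)$. Parametrize $\gamma*\gamma$ by $[-L,L]$. Let $Q_m$
be the orthogonal projection onto the first $m$ coordinates, and let $\rho_m$ be
the pseudometric of Lemma \ref{hyp}(ii) for the path $Q_m(\gamma*\gamma)$.

Orthogonal projections do not increase length and preserve equality of
signatures. So by Lemma \ref{hyp}(iii), $\rho_m\le\rho_{m+1}$. The limit $\rho$
of these pseudometrics is admissible for $\gamma*\gamma$. Applying
Lemma \ref{square} to each $Q_m\gamma$, we get
$$
\rho(-L,L)\le L+\|\Delta\| .
$$

\noindent{\bf Step 3.}
Put $c=(L-\|\Delta\|)/2$. Since $2L-\rho(-L,L)\ge2c$, Lemma \ref{tree}(iii) shows
that the two halves of $\gamma*\gamma$ overlap for time at least $c$:
$$
\gamma(L-t)-\gamma(L)=\gamma(t)-\gamma(0)\qquad\text{for } 0\le t\le c .
$$
Thus $\gamma=\alpha*\beta*\alpha^{-1}$ with $\alpha=\gamma|_{[0,c]}$ and
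$\beta=\gamma|_{[c,L-c]}$. Taking $t=c$, we see that the increment of $\beta$ is
$\Delta$. The length of $\beta$ is $L-2c=\|\Delta\|$. In a Hilbert space such a
path is a straight segment, and Theorem \ref{log} follows. \qed

\section*{References}

\noindent [AH] L. Ahlfors, M. Heins, Questions of regularity connected with the
Phragm\'en--Lindel\"of principle, Ann. of Math. 50, 1949, 341--346.

\noindent [BG1] H. Boedihardjo, X. Geng, A non-vanishing property for the
signature of a path, C. R. Math. Acad. Sci. Paris 357, 2019, 120--129.

\noindent [BG2] H. Boedihardjo, X. Geng, $SL_2(\R)$-developments and signature
asymptotics for planar paths with bounded variation, Rev. Mat. Iberoam. 39, 2023.

\noindent [BGLY] H. Boedihardjo, X. Geng, T. Lyons, D. Yang, The signature of a
rough path: uniqueness, Adv. Math. 293, 2016, 720--737.

\noindent [BGW] H. Boedihardjo, X. Geng, S. Wang, Cartan's path development, the
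logarithmic signature and a conjecture of Lyons--Sidorova, Preprint, 2025.

\noindent [CLN] J. Chang, T. Lyons, H. Ni, Super-multiplicativity and a lower
bound for the decay of the signature of a path of finite length, C. R. Math.
Acad. Sci. Paris 356, 2018, 720--724; corrigendum in the same volume.

\noindent [Ch] K.-T. Chen, Integration of paths --- a faithful representation of
paths by noncommutative formal power series, Trans. AMS 89, 1958, 395--407.

\noindent [DP] A. Dyubina, I. Polterovich, Explicit constructions of universal
$\R$-trees and asymptotic geometry of hyperbolic spaces, Bull. London Math. Soc.
33, 2001, 727--734.

\noindent [Ev] S. N. Evans, Probability and real trees, Lecture Notes in Math.
1920, Springer, 2008.

\noindent [FLS] P. Friz, T. Lyons, A. Seigal, Rectifiable paths with polynomial
log-signature are straight lines, Bull. London Math. Soc. 56, 2024.

\noindent [GhH] E. Ghys, P. de la Harpe (eds.), Sur les groupes hyperboliques
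d'apr\`es Mikhael Gromov, Birkh\"auser, 1990.

\noindent [HL] B. Hambly, T. Lyons, Uniqueness for the signature of a path of
bounded variation and the reduced path group, Ann. of Math. 171, 2010, 109--167.

\noindent [LCL] T. Lyons, M. Caruana, T. L\'evy, Differential equations driven by
rough paths, Lecture Notes in Math. 1908, Springer, 2007.

\noindent [LS] T. Lyons, N. Sidorova, On the radius of convergence of the
logarithmic signature, Illinois J. Math. 50, 2006, 763--790.

\noindent [LX] T. Lyons, W. Xu, Hyperbolic development and inversion of
signature, J. Funct. Anal. 272, 2017, 2933--2955.

\noindent [Ra] T. Ransford, Potential theory in the complex plane, Cambridge
Univ. Press, 1995.

\end{document}
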